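\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Dm}{\mathcal{D}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\title{A Sharp Threshold for Quasi-Gaussianity of the Stochastic Navier-Stokes Equations with No-Slip Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 2D Navier-Stokes equations in a smooth bounded domain, with the no-slip condition and the noise $A^{-\gamma}dW$, where $A$ is the Stokes operator. On the torus the invariant measure is known to be equivalent to the Gaussian invariant measure of the linear equation for every $\gamma>0$. We prove that in a bounded domain this holds if and only if $\gamma<3/4$. For $\gamma\geq 3/4$ the transition probabilities and the invariant measures are singular with respect to every Gaussian measure, and one snapshot of the velocity determines the viscosity without knowledge of the noise. The singularity result extends to degenerate noise and to Leray solutions in three dimensions.
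\end{abstract}

\section{Introduction}

Stochastic partial differential equations are a standard model for fluids under persistent random forcing, and their invariant measures describe the statistically steady states of the flow. Much is known about the existence and uniqueness of these measures, but very little about their form. One natural way to describe them is by comparison with the linear equation, whose invariant measure is an explicit Gaussian. The problem of \emph{quasi-Gaussianity} is to decide whether the two measures are equivalent, that is, whether they have the same null sets.

The answer matters for two reasons. If the measures are equivalent, every almost sure property of the Gaussian field holds for the nonlinear flow. If they are singular, a single observation of the flow at one instant detects the nonlinearity with certainty, and it may reveal parameters that are hidden in the linear model.

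For the 2D Navier-Stokes equations on the torus with space-time white noise, the two measures coincide \cite{DD}. For colored noise, Mattingly and Suidan \cite{MS} proved equivalence under hyperviscosity, using a time-shifted Girsanov transformation; see also \cite{MRS}. Ordinary viscosity is the borderline case for that method, and Hairer, Kusuoka and Nagoji \cite{HKN} showed that for a large class of equations the laws become singular at the borderline. The periodic problem was settled by Coe, Hairer and Tolomeo \cite{CHT}, who proved equivalence for the noise $(-\Delta)^{-\gamma}dW$ with \emph{every} $\gamma>0$. For the deterministic flow with Gaussian data, see \cite{NT}.

The comparison in \cite{CHT} is carried out on the torus. The classical ergodic theory of the equations \cite{Fl,FM,Fe}, on the other hand, is set in bounded domains with the physical no-slip condition. To our knowledge neither equivalence nor singularity was known there for any $\gamma>0$. We resolve this problem, and find that the answer differs from the periodic one.

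Let $\Dm\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected open set with smooth boundary. We consider
\begin{equation}\label{eq:NS}
 du+\big((u\cdot\nabla)u-\nu\Delta u+\nabla\pi\big)dt=\sigma\,dW,\qquad
 \nabla\cdot u=0,\qquad u|_{\partial\Dm}=0,
\end{equation}
where $\nu>0$ and $W$ is a cylindrical Wiener process on the space $H$ of finite energy velocity fields. The main example is $\sigma=A^{-\gamma}$, with $A$ the Stokes operator. In this case the linear equation has the invariant measure
\begin{equation}\label{eq:mu}
 \mu=\mathcal N\big(0,(2\nu)^{-1}A^{-2\gamma-1}\big).
\end{equation}

\begin{Thm}\label{thm:main}
Let $d=2$, $\nu>0$ and $\sigma=A^{-\gamma}$ with $\gamma>0$. Let $\rho$ be either the law of $u(t)$, for any $t>0$ and any initial condition in $H$, or an invariant probability measure of \eqref{eq:NS}.
\begin{itemize}
\item[(i)] If $\gamma<3/4$, then $\rho$ is equivalent to $\mu$.
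\item[(ii)] If $\gamma\geq3/4$, then $\rho$ is singular with respect to every Gaussian measure on $H$.
\end{itemize}
\end{Thm}

Part (ii) is a case of Theorem~\ref{thm:sing} below, which allows degenerate noise, even a single Brownian motion. That theorem also applies in three dimensions, where it covers every power law $A^{-\gamma}$ with finite energy input. Its proof produces an explicit functional of the single field $u(t)$ which equals $\nu$ almost surely. Earlier estimators of the viscosity, such as those in \cite{CGH,NS}, use a trajectory observed over an interval of time.

Both parts use the splitting of $u$ into a Gaussian solution of the Stokes equation and a residual, which goes back to \cite{BT,Fl}. We use it in the manner of Cialenco and Glatt-Holtz \cite{CGH}: the residual is smoother than the Gaussian part and so is negligible in the high modes. As in their treatment of the Dirichlet problem, the gain is limited because the nonlinear term belongs to $D(A^\beta)$ only for $\beta<1/4$.

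The singularity comes from a nonlinear compatibility condition at the wall. Such conditions are classical for deterministic flows \cite{Te2,HR}, and their formulation through harmonic functions is related to the integral conditions of \cite{QV}. A compatibility condition involving the noise coefficient appears in \cite{anon}. In our setting $u(t)$ may be too rough for the condition to hold pointwise, and at $\gamma=3/4$ it survives only after averaging over scales.

For the equivalence we take from \cite{CHT} the idea of conjugating the transport term so that it preserves $\mu$. We apply it only to finitely many modes, with a low frequency advecting field. We then bound the relative entropy one dyadic shell at a time. This requires only a small power gain over the trivial estimate, and an elementary bound on the Stokes pressure provides that gain. The combination of the entropy inequality with a Feynman-Kac bound is borrowed from hydrodynamic limits \cite{GPV,KL}. Entropy and logarithmic Sobolev estimates were used to prove absolute continuity of invariant measures in \cite{BDR,GK}.

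Section~\ref{sec:setting} fixes the setting and collects the known results that we use. In Section~\ref{sec:heur} we explain the exponent $3/4$, derive the estimator and state the general singularity theorem. That theorem is proved in Section~\ref{sec:sing}. Section~\ref{sec:equiv} contains the proof of Theorem~\ref{thm:main}(i).

\section{Mathematical Setting of the Problem}\label{sec:setting}

\subsection{Function Spaces and the Stokes Operator}

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence free fields on $\Dm$. We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and norm of $L^2$, $\|f\|=|\nabla f|$, and $\|\cdot\|_p$ for the norm of $L^p$. The Leray projection onto $H$ is $\mathcal P$. The Stokes operator $A=-\mathcal P\Delta$ has domain $V\cap H^2$, eigenvalues $0<\lambda_1\leq\lambda_2\leq\cdots$ and smooth orthonormal eigenfunctions $e_k$. We set
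\[
 \Pi_\Lambda=\mathbf 1_{[0,\Lambda]}(A),\qquad \Pi_\Lambda^\perp=I-\Pi_\Lambda .
\]
For $\theta>0$, $D(A^{-\theta})$ is the dual of $D(A^\theta)$. The letter $c$ denotes a constant which may change from line to line.

We use the following standard facts.
\begin{itemize}
\item[(S1)] $\#\{k:\lambda_k\leq\Lambda\}\leq c\Lambda^{d/2}$, and $D(A^\theta)\subset H^{2\theta}$ continuously for $\theta\geq0$ \cite{CF}. In particular $\|f\|_{C^2}\leq c|A^2f|$.
\item[(S2)] For $0\leq\beta<1/4$, $\mathcal P$ is bounded from $H^{2\beta}$ into $D(A^\beta)$ \cite{FuM}.
\item[(S3)] For $1<p<\infty$, $\mathcal P$ is bounded on $L^p$ \cite{FwM}, and $-A$ generates a bounded analytic semigroup on $\mathcal PL^p$, with domain $W^{2,p}\cap W_0^{1,p}\cap\mathcal PL^p$ \cite{Gi}. Thus for $k=0,1$ and bounded $r>0$,
\[
 \|A^ke^{-rA}f\|_p\leq cr^{-k}\|f\|_p,\qquad \|A^ke^{-rA}f\|_{W^{2,p}}\leq cr^{-k-1}\|f\|_p .
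\]
\item[(S4)] Multiplication by $f$ has norm at most $c\|f\|_{C^k}$ on $H^r$ for $0\leq r\leq k$. Moreover
\[
 \|fg\|_{H^r}\leq c\big(\|f\|_\infty\|g\|_{H^r}+\|f\|_{H^r}\|g\|_\infty\big),\qquad r\geq0 .
\]
If $d=2$, $r_1,r_2<1$ and $r_1+r_2\geq 1$, multiplication is bounded from $H^{r_1}\times H^{r_2}$ into $H^{r_1+r_2-1}$.
\end{itemize}

\subsection{The Stochastic Stokes Equation}

Fix a filtered probability space carrying $W$. Throughout, $A^\gamma\sigma$ is a bounded operator on $H$, with $\gamma>0$ if $d=2$ and $\gamma>3/4$ if $d=3$. Put
\[
 z(t)=\int_0^te^{-\nu(t-r)A}\sigma\,dW(r).
\]
When $\sigma=A^{-\gamma}$ we also use the stationary process $\bar z(t)=z(t)+e^{-\nu tA}z_0$, where $z_0$ is $\mathcal F_0$-measurable with law $\mu$.

\begin{Lem}\label{lem:z}
\begin{itemize}
\item[(i)] $\Var(z(t),g)\leq c|A^{-\gamma-1/2}g|^2$. The paths of $z$ are continuous in $D(A^\theta)$ for $\theta<\gamma+1/2-d/4$. If $d=2$ they are also continuous in $C(\overline\Dm)$.
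\item[(ii)] If $\gamma>d/4$, then $\sigma$ is Hilbert-Schmidt and $z\in C^\alpha([0,T];C^1(\overline\Dm))$ a.s., for some $\alpha>0$. Moreover, for each $t>0$,
\[
 \E\big|z(t)-z(t-r)-\sigma(W(t)-W(t-r))\big|^2=o(r)\quad\text{as }r\downarrow0 .
\]
\item[(iii)] If $d=2$, $\sigma=A^{-\gamma}$ and $\gamma<1$, then (i) holds for $\bar z$, and $\E\|\Pi_K^\perp\bar z(t)\|_\infty^2\leq cK^{-\gamma}$ for $K\geq1$.
\end{itemize}
\end{Lem}

\begin{proof}
Since $|\sigma^*g|\leq c|A^{-\gamma}g|$, the It\^o isometry gives the variance bound in (i). It also gives, for $0\leq\epsilon\leq1/2$,
\[
 \Var(z(t)-z(t'),g)\leq c|t-t'|^{2\epsilon}|A^{\epsilon-\gamma-1/2}g|^2 .
\]
Both bounds hold for $\bar z$ as well. Taking $g=\lambda_k^\theta e_k$, summing over $k$ and applying Kolmogorov's criterion yields continuity in $D(A^\theta)$.

For small $\epsilon$, the space $D(A^{\gamma+1/2-\epsilon})$ embeds in a H\"older space $C^{\alpha'}$ when $d=2$, and in $C^{1,\alpha'}$ when $\gamma>d/4$. We may therefore take for $g$ point evaluations of the field, respectively of its gradient, and their differences. Kolmogorov's criterion in $(t,x)$ gives the remaining path properties. For (iii) we argue in the same way, starting from
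\[
 \Var(\Pi_K^\perp\bar z(t),g)\leq cK^{-\gamma}|A^{-(1+\gamma)/2}g|^2,\qquad D(A^{(1+\gamma)/2})\subset C^\gamma .
\]

Finally, $\sum_k\lambda_k^{-2\gamma}<\infty$ when $\gamma>d/4$. The expression in (ii) is the second moment of
\[
 (e^{-\nu rA}-I)z(t-r)+\int_{t-r}^t(e^{-\nu(t-r')A}-I)\sigma\,dW(r').
\]
It is bounded by $cr\sum_k\lambda_k^{-2\gamma}\min\{r\lambda_k,1\}$, which is $o(r)$ by dominated convergence.
\end{proof}

\subsection{The Nonlinear Term}

Let $B(f,g)=\mathcal P((f\cdot\nabla)g)$ and $B(f)=B(f,f)$. For $f\in H$ with $f\otimes g\in L^2$, we define $B(f,g)\in V'$ by $\langle B(f,g),w\rangle=-\int(f\cdot\nabla w)\cdot g$. For smooth $a\in V$, the operator $B(a,\cdot)$ is skew-symmetric.

\begin{Lem}\label{lem:B}
\begin{itemize}
\item[(i)] For $0\leq\theta<3/4$,
\begin{equation}\label{eq:B}
 |A^{\theta-1/2}B(f,g)|\leq c\|f\otimes g\|_{H^{2\theta}} .
\end{equation}
\item[(ii)] Let $d=2$, let $a\in V$ be smooth, and put $S_{jk}=(B(a,e_k),e_j)=-S_{kj}$. Then for $M\geq1$,
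\begin{equation}\label{eq:S}
 \sum_jS_{jk}^2\leq c\|a\|_{C^1}^2\lambda_k,\qquad
 \sum_{\lambda_j,\lambda_k\leq M}S_{jk}^2(\lambda_j-\lambda_k)^2\leq c\|a\|_{C^1}^2M^{7/2}.
\end{equation}
\end{itemize}
\end{Lem}

\begin{proof}
(i) The map $F\mapsto\mathcal P\operatorname{div}F$ is bounded from $L^2$ into $V'$. By (S2) it is bounded from $H^{2\theta}$ into $D(A^{\theta-1/2})$ for $1/2\leq\theta<3/4$. The other exponents follow by interpolation.

(ii) The first bound follows from $|B(a,e_k)|\leq\|a\|_\infty\|e_k\|$. For the second, take $f\in\Pi_MH$ and write $Af=-\Delta f+\nabla\pi$, where $\pi$ has mean zero. This is the Stokes pressure, studied in detail in \cite{LLP}; we need only a crude bound. Solve $-\Delta\psi=\pi$ with $\partial_n\psi=0$. Since $(Af,\nabla\psi)=0$,
\[
 |\pi|^2=(\Delta f,\nabla\psi)=\int_{\partial\Dm}\partial_nf\cdot\nabla\psi-\int_\Dm\nabla f:\nabla^2\psi .
\]
Elliptic regularity and the trace inequality $\|g\|_{L^2(\partial\Dm)}^2\leq c|g|\,\|g\|_{H^1}$ give $|\pi|\leq c\|f\|^{1/2}|Af|^{1/2}$. Because $a$ vanishes on $\partial\Dm$, and $a$ and $f$ are divergence free, integration by parts yields
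\[
 (B(a,f),Af)=\sum_{i,l}\int_\Dm\partial_ia_l\,\big(\partial_lf\cdot\partial_if-\pi\,\partial_lf_i\big).
\]
Hence $|(B(a,f),Af)|\leq c\|a\|_{C^1}M^{5/4}|f|^2$. On the other hand,
\[
 (B(a,f),Af)=\tfrac12\sum_{j,k}S_{jk}(\lambda_j-\lambda_k)(f,e_j)(f,e_k).
\]
The matrix $\big(S_{jk}(\lambda_j-\lambda_k)\big)_{\lambda_j,\lambda_k\leq M}$ is symmetric, so its operator norm is at most $c\|a\|_{C^1}M^{5/4}$. It has at most $cM$ rows, and \eqref{eq:S} follows.
\end{proof}

\subsection{Solutions and Regular Times}

We write $u=z+v$, where the residual $v$ solves
\begin{equation}\label{eq:v}
 \partial_tv+\nu Av+B(z+v)=0,\qquad v(0)=u(0).
\end{equation}
In two dimensions this equation is covered by a routine variant of the classical theory.

\begin{Lem}\label{lem:det}
Let $d=2$, $a\in L^4(0,T;L^4\cap H)$, $\chi\in C([0,T])$, $f\in L^2(0,T;V')$ and $w_0\in H$. Then
\[
 \partial_tw+\nu Aw+B(a,w)+B(w,a)+\chi(t)B(w)=f,\qquad w(0)=w_0,
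\]
has a unique solution in $C([0,T];H)\cap L^2(0,T;V)$. If also $a\in L^\infty(0,T;V)$, $f\in L^2(0,T;H)$ and $w_0\in V$, then $w\in C([0,T];V)\cap L^2(0,T;D(A))$.
\end{Lem}

\begin{proof}
The Galerkin proof in \cite[Chapter III]{Te1} applies. The factor $\chi$ does not affect the cancellation $\langle B(w),w\rangle=0$. In the two energy estimates, the terms containing $a$ are controlled by $\langle B(a,w),w\rangle=0$ and
\[
 |\langle B(w,a),w\rangle|\leq c\|a\|_4|w|^{1/2}\|w\|^{3/2},\qquad
 |B(a,w)|+|B(w,a)|\leq c\|a\|\,\|w\|^{1/2}|Aw|^{1/2}.\qedhere
\]
\end{proof}

For $d=2$ we take $a=z$, $\chi=1$ and $f=-B(z)$. This defines a Markov process on $H$, whose transition probabilities we denote by $P_t(x,\cdot)$. For the existence of invariant measures see \cite{Fl,BL}. If $\gamma>1/2$, the second part of the lemma shows that $u$ is continuous in $V$ for $t>0$, and up to $t=0$ when $u(0)\in V$.

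For $d=3$, a \emph{solution} means a Leray solution. This is an adapted process $u$ such that, almost surely, $v=u-z$ is weakly continuous in $H$, belongs to $L^\infty_{loc}(H)\cap L^2_{loc}(V)$, solves \eqref{eq:v}, and satisfies
\[
 |v(t)|^2+2\nu\int_{t_0}^t\|v\|^2dr\leq|v(t_0)|^2-2\int_{t_0}^t(u\cdot\nabla z,v)\,dr
\]
for almost every $t_0$ and all $t>t_0$. Such solutions, including stationary ones, are constructed in \cite{FR,Ro}.

We call a deterministic time $t>0$ \emph{regular} if, almost surely, $u$ is bounded in $V$ on $[t-r,t]$ for some random $r>0$.

\begin{Lem}\label{lem:regtimes}
Let $\gamma>d/4$. If $d=2$, every $t>0$ is regular. If $d=3$, almost every $t>0$ is regular.
\end{Lem}

\begin{proof}
The case $d=2$ was noted above. For $d=3$ we use Leray's argument. Fix a path. Since $z$ and $\nabla z$ are bounded, the terms of \eqref{eq:v} containing $z$ are of lower order, and the classical local existence and weak-strong uniqueness theorems \cite{CF,Te1} apply. Almost every $t_0$ has $v(t_0)\in V$ and is a starting time for the energy inequality. For each such $t_0$, $v$ is continuous in $V$ on some interval $[t_0,t_0+r)$. Let $O$ be the union of the intervals $(t_0,t_0+r)$. Any such $t_0$ outside $O$ is the left endpoint of a component of $O$, and there are only countably many components. Thus $O$ has full measure, and Fubini's theorem completes the proof.
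\end{proof}

\section{The Critical Exponent: Heuristic Derivation and the Main Results}\label{sec:heur}

The discussion in this paragraph is formal. Since $v$ vanishes on the wall, so does $\partial_tv$, and \eqref{eq:v} gives
\begin{equation}\label{eq:wall}
 \nu Av+B(u)=0\quad\text{on }\partial\Dm .
\end{equation}
Although $(u\cdot\nabla)u$ vanishes on the wall, its projection $B(u)$ in general does not. So $Av$ has a nonzero trace, and $v\notin D(A^{5/4})$. The Cameron-Martin space of $\mu$ is $D(A^{\gamma+1/2})$. We therefore expect the boundary behavior of $v$ to be visible through the fluctuations of $z$ exactly when $\gamma+1/2\geq5/4$.

To measure the trace in \eqref{eq:wall}, we test against fields that concentrate at the wall. Let $\mathcal H$ be a countable family of homogeneous harmonic polynomials of degree at least $2$ which contains $x_1x_2$ and spans all such polynomials. For $\varphi\in\mathcal H$ of degree $k$ put
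\[
 \Psi_{il}=\frac{x_l\partial_i\varphi-x_i\partial_l\varphi}{d+k-2},\qquad\text{so that}\qquad\sum_l\partial_l\Psi_{il}=\partial_i\varphi .
\]
Let $\Dm_j=\{x\in\Dm:\operatorname{dist}(x,\partial\Dm)\leq2^{-j}\}$. Choose $\eta_j\in C_c^\infty(\Dm)$ with $0\leq\eta_j\leq1$, $\eta_j=1$ outside $\Dm_j$, and $\|\nabla\eta_j\|_\infty\leq c2^j$. Define the field $g_j$ by
\[
 (g_j)_i=\sum_l\partial_l(\eta_j\Psi_{il}).
\]
It is smooth and compactly supported, and it is divergence free because $\Psi$ is antisymmetric. For $f\in H$ we set
\begin{equation}\label{eq:stat}
 \ell_n^\varphi(f)=-\frac1n\sum_{j=1}^n\int_\Dm f\cdot\Delta g_j,\qquad
 Q_\varphi(f)=\sum_{i,l}\int_\Dm f_if_l\,\partial_i\partial_l\varphi .
\end{equation}
These are continuous linear and quadratic forms on $H$, and they do not involve $\nu$ or $\sigma$. For example, $Q_{x_1x_2}(f)=2\int f_1f_2$. We will see that \eqref{eq:wall} takes the form $\nu\ell_n^\varphi(u)\to Q_\varphi(u)$. Accordingly, let $\mathcal M_\nu$ be the Borel set of all $f\in H$ such that
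\[
 \lim_{n\to\infty}\nu\ell_n^\varphi(f)=Q_\varphi(f)\ \text{ for all }\varphi\in\mathcal H,
 \qquad Q_\varphi(f)\neq0\ \text{ for some }\varphi\in\mathcal H .
\]
The sets $\mathcal M_\nu$, $\nu>0$, are pairwise disjoint.

\begin{Thm}\label{thm:sing}
Suppose that $A^\gamma\sigma$ is bounded, with $\gamma\geq3/4$ if $d=2$ and $\gamma>3/4$ if $d=3$. Suppose also that
\begin{equation}\label{eq:N}
 Q_\varphi(h)\neq0\quad\text{for some }\varphi\in\mathcal H\text{ and some }h\text{ in the range of }\sigma .
\end{equation}
Let $u$ be a solution of \eqref{eq:NS}. The following hold for every $t>0$ if $d=2$, and for almost every $t>0$ if $d=3$.
\begin{itemize}
\item[(i)] Almost surely $u(t)\in\mathcal M_\nu$ and, with $\varphi$ as in \eqref{eq:N},
\[
 \lim_{n\to\infty}\frac{Q_\varphi(u(t))}{\ell_n^\varphi(u(t))}=\nu .
\]
\item[(ii)] The law of $u(t)$ is singular with respect to every Gaussian measure on $H$.
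\end{itemize}
In particular, in both dimensions, the law of a stationary solution at a fixed time is singular with respect to every Gaussian measure. Two such laws with different viscosities are mutually singular, even if the noises differ.
\end{Thm}

\begin{Rmk}\label{rmk:N}
The form $Q_{x_1x_2}$ does not vanish identically on $H$. To see this, take $h=(\partial_2\psi,-\partial_1\psi)$, with a zero third component if $d=3$, where $\psi$ is a bump function times $\sin(M(x_1+x_2))$ and $M$ is large. Hence \eqref{eq:N} holds whenever $\sigma$ has dense range, and Theorem~\ref{thm:main}(ii) follows from Theorem~\ref{thm:sing}. Condition \eqref{eq:N} also holds for a rank one noise in a generic direction. Some such condition is needed: in a disk forced from rest by a circular eigenfunction, $B(u)=0$ and $u$ is Gaussian.
\end{Rmk}

\begin{Rmk}
The scaling $u\mapsto\kappa u(\kappa t)$ sends $(\nu,\sigma)$ to $(\kappa\nu,\kappa^{3/2}\sigma)$. So Theorem~\ref{thm:main} also holds for $\sigma=bA^{-\gamma}$, $b>0$, with the covariance of $\mu$ multiplied by $b^2$. For $\gamma<3/4$, the parameters $(\nu,b)$ and $(4\nu,2b)$ then give equivalent laws. Thus, when $d=2$ and $b$ is unknown, one snapshot determines $\nu$ if and only if $\gamma\geq3/4$.
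\end{Rmk}

\section{Proof of Singularity}\label{sec:sing}

In this section the hypotheses of Theorem~\ref{thm:sing} are in force and $t$ is a fixed regular time. By Lemma~\ref{lem:regtimes}, it suffices to prove (i) and (ii) at such a time.

\subsection{Regularity of the Residual}

\begin{Lem}\label{lem:boot}
Almost surely there are $t_0<t$ and $\alpha\in(0,1)$ such that $u\in C^\alpha([t_0,t];C^1(\overline\Dm))$. Moreover $|v(t)-v(t-r)|=O(r^{7/8})$ as $r\downarrow0$.
\end{Lem}

\begin{proof}
We use the formula
\begin{equation}\label{eq:mild}
 v(t')=e^{-\nu(t'-t_0)A}v(t_0)-\int_{t_0}^{t'}e^{-\nu(t'-r)A}B(u(r))\,dr
\end{equation}
three times, each time on a smaller interval ending at $t$. Recall that $z$ is bounded in $C^1$.

Since $u$ is bounded in $V$, $(u\cdot\nabla)u$ is bounded in $L^{3/2}$, and so $B(u)$ is bounded in $D(A^{-1/4})$. By \eqref{eq:mild}, $v$ is bounded in $D(A^{5/8})\subset W^{1,12/5}\cap L^{12}$.

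It follows that $B(u)$ is bounded in $H$. Hence $v$ is bounded in $D(A^{7/8})\subset W^{1,4}\cap L^\infty$. These two bounds and \eqref{eq:mild} give the last assertion of the lemma.

Now $B(u)$ is bounded in $L^4$. By (S3) and the inequality $\|f\|_{C^1}\leq c\|f\|_{W^{2,4}}^{7/8}\|f\|_4^{1/8}$,
\[
 \|A^ke^{-rA}f\|_{C^1}\leq cr^{-k-7/8}\|f\|_4,\qquad k=0,1.
\]
Thus $v$ is H\"older continuous of order $1/8$ with values in $C^1(\overline\Dm)$. Lemma~\ref{lem:z}(ii) completes the proof.
\end{proof}

\subsection{The Compatibility Condition}

\begin{Prop}\label{prop:wall}
For every $\varphi\in\mathcal H$, $\nu\ell_n^\varphi(u(t))\to Q_\varphi(u(t))$ almost surely.
\end{Prop}

\begin{proof}
The field $g_j-\nabla\varphi$ is supported in $\Dm_j$ and bounded by $c2^j$, and $\nabla\varphi$ is orthogonal to $H$. So for $f\in H$ we have $|(f,g_j)|\leq c2^j\|f\|_{L^1(\Dm_j)}$. Since $\Dm_j$ has measure at most $c2^{-j}$, this gives
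\begin{equation}\label{eq:g}
 |(f,g_j)|\leq c
 \begin{cases}
 2^{j/p}\|f\|_p,& f\in H\cap L^p,\ p\geq2,\\
 2^{-j/2}\|f\|,& f\in V,\\
 2^{-j}\|\nabla f\|_\infty,& f\in V\cap C^1(\overline\Dm).
 \end{cases}
\end{equation}
The second line uses Hardy's inequality. Note also that $\ell_n^\varphi(f)=\frac1n\sum_{j\leq n}(f,Ag_j)$.

\emph{The Gaussian part.} By \eqref{eq:g}, $|g_j|\leq c2^{j/2}$ and $|A^{-1/2}g_j|\leq c2^{-j/2}$. Hence
\[
 |(A^{-1/4}g_i,A^{-1/4}g_j)|\leq c2^{-|i-j|/2}.
\]
Since $\gamma\geq3/4$, Lemma~\ref{lem:z}(i) gives
\[
 \Var\ell_n^\varphi(z(t))\leq\frac c{n^2}\Big|A^{-1/4}\sum_{j\leq n}g_j\Big|^2\leq\frac cn .
\]
These variables are centered and Gaussian, so $\ell_n^\varphi(z(t))\to0$ a.s.\ by the Borel-Cantelli lemma.

\emph{The residual.} Let $f(r)=B(u(r))$. By Lemma~\ref{lem:boot} and (S3), $f\in C^\alpha([t_0,t];L^p)$ for all $p<\infty$, with $\alpha$ independent of $p$. From \eqref{eq:mild},
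\begin{equation}\label{eq:test}
 \nu(v(t),Ag_j)+(f(t),g_j)=(w,g_j)-\nu\int_0^{t-t_0}\big(Ae^{-\nu rA}[f(t-r)-f(t)],g_j\big)\,dr,
\end{equation}
where
\[
 w=\nu Ae^{-\nu(t-t_0)A}v(t_0)+e^{-\nu(t-t_0)A}f(t)\in V .
\]
By \eqref{eq:g}, $(w,g_j)\to0$. Choose $p>\max\{3,2/\alpha\}$, so that $W^{2,p}\subset C^1(\overline\Dm)$. By (S3) and the first and third lines of \eqref{eq:g}, the integrand in \eqref{eq:test} is bounded by a random constant times
\[
 r^{\alpha-1}\min\{2^{j/p},\,2^{-j}r^{-1}\}\leq r^{\alpha/2-1}\,2^{j(1/p-\alpha/2)} .
\]
The right side of \eqref{eq:test} therefore tends to zero.

Finally, $(u\cdot\nabla)u$ is $O(2^{-j})$ on $\Dm_j$ at time $t$, because $u(t)$ is $C^1$ and vanishes on the wall. Thus
\[
 (f(t),g_j)=\int_\Dm(u\cdot\nabla)u\cdot g_j\longrightarrow\int_\Dm(u\cdot\nabla)u\cdot\nabla\varphi=-Q_\varphi(u(t)).
\]
We conclude that $\nu(v(t),Ag_j)\to Q_\varphi(u(t))$. Averaging over $j$ and adding the Gaussian part proves the proposition.
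\end{proof}

\subsection{Comparison with Gaussian Measures}

Fix $\varphi$ and $h=\sigma k$ as in \eqref{eq:N}. Write $Q=Q_\varphi$, and let $Q(\cdot,\cdot)$ be the associated symmetric bilinear form. The next proof uses a one-step approximation of the kind introduced in \cite{FP} and applied to the Navier-Stokes equations in \cite{DR}.

\begin{Lem}\label{lem:nonzero}
For every $m\in H$, $\Prb\big(Q(u(t)-m)=0\big)=0$.
\end{Lem}

\begin{proof}
Let $\Phi$ be a continuous polynomial on $H$ of degree at most two. We first show that
\begin{equation}\label{eq:anti}
 \Prb\big(\Phi(u(t))=0,\ \sigma^*\nabla\Phi(u(t))\neq0\big)=0 .
\end{equation}
Put $\xi_r=\sigma(W(t)-W(t-r))$ and
\[
 X_r=\Phi(u(t-r))+(\nabla\Phi(u(t-r)),\xi_r).
\]
By Lemmas~\ref{lem:z}(ii) and~\ref{lem:boot}, $r^{-1/2}(u(t)-u(t-r)-\xi_r)\to0$ in probability. Hence $r^{-1/2}(\Phi(u(t))-X_r)\to0$ in probability. Given $\mathcal F_{t-r}$, the variable $X_r$ is Gaussian with variance $r|\sigma^*\nabla\Phi(u(t-r))|^2$. For $\epsilon,\delta>0$ it follows that
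\begin{align*}
 &\Prb\big(\Phi(u(t))=0,\ |\sigma^*\nabla\Phi(u(t))|>2\delta\big)\\
 &\qquad\leq\limsup_{r\downarrow0}\Prb\big(|X_r|\leq\epsilon\sqrt r,\ |\sigma^*\nabla\Phi(u(t-r))|>\delta\big)\leq\epsilon/\delta .
\end{align*}
Letting $\epsilon\to0$ and then $\delta\to0$ gives \eqref{eq:anti}.

Now take $\Phi_1(f)=Q(f-m,h)$. Since $(\sigma^*\nabla\Phi_1,k)=Q(h)\neq0$, we get $\Phi_1(u(t))\neq0$ a.s. Next take $\Phi_2(f)=Q(f-m)$. Since $(\sigma^*\nabla\Phi_2,k)=2\Phi_1$, we get $\Phi_2(u(t))\neq0$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Part (i) follows from Proposition~\ref{prop:wall} and Lemma~\ref{lem:nonzero} with $m=0$.

For (ii), let $X$ be a Gaussian random element of $H$. If $\Prb(X\in\mathcal M_\nu)=0$, singularity follows from (i). Suppose that $\Prb(X\in\mathcal M_\nu)>0$. Write $X=m+\sum_i\xi_if_i$, with orthogonal vectors $f_i$ and independent standard normal variables $\xi_i$.

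Let $f\neq0$ be a finite linear combination of the $f_i$. Then $X=X'+\xi f$, where $\xi$ is a nondegenerate real Gaussian variable independent of $X'$. By Fubini's theorem, some line $\{x+rf:r\in\mathbb R\}$ meets $\mathcal M_\nu$ in infinitely many points. The functions $r\mapsto\nu\ell_n^\varphi(x+rf)$ are affine and converge at these points. They therefore converge everywhere to an affine function, which agrees with $Q(x+rf)$ at infinitely many values of $r$. This forces $Q(f)=0$.

By continuity, $Q(X-m)=0$ almost surely. By Lemma~\ref{lem:nonzero}, $Q(u(t)-m)\neq0$ almost surely. The two laws are thus singular.

For a stationary solution the law of $u(t)$ does not depend on $t$, so we may choose $t$ regular. The last assertion follows because the sets $\mathcal M_\nu$ are disjoint.
\end{proof}

\section{Proof of Equivalence}\label{sec:equiv}

From now on $d=2$, $\sigma=A^{-\gamma}$ and $0<\gamma<3/4$. We fix the exponents
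\[
 s=\gamma+\tfrac12,\qquad \delta=\tfrac12\min\{\gamma,\tfrac34-\gamma\},\qquad
 \theta=\max\{\gamma,\tfrac12\}+\delta,\qquad \kappa=\delta^2/400 .
\]
They satisfy
\begin{equation}\label{eq:exps}
 \gamma+\delta\leq\theta\leq s-\delta,\qquad \tfrac12+\delta\leq\theta<\tfrac34 .
\end{equation}
The essential use of $\gamma<3/4$ is that \eqref{eq:B} is available for an exponent $\theta>\gamma$.

\subsection{Reduction to Gaussian Initial Data}

The equivalence of the transition probabilities to one another is known for a range of $\gamma$ \cite{FM,Fe}. We prove it for our whole range by a coupling with change of measure, as in \cite{ATW}.

\begin{Lem}\label{lem:coupling}
The measures $P_t(x,\cdot)$, $t>0$, $x\in H$, are mutually equivalent.
\end{Lem}

\begin{proof}
Let $E=H$ if $\gamma\leq1/2$ and $E=V$ otherwise. Take $x,y\in E$ and $T>0$, and let $u$ start from $x$. Let $w$ be the adapted solution given by Lemma~\ref{lem:det} with $a=u$, $\chi(t)=1-t/T$, $f=0$ and $w_0=y-x$. For either choice of $E$ we have $A^\gamma w\in L^2(0,T;H)$ a.s.

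The process $\tilde u=u+\chi w$ satisfies $\tilde u(0)=y$ and $\tilde u(T)=u(T)$. It solves \eqref{eq:NS} with $W$ replaced by $W-T^{-1}\int_0^\cdot A^\gamma w\,dr$. Stop this shift when $\int_0^t|A^\gamma w|^2dr$ reaches $R$, and apply Girsanov's theorem and pathwise uniqueness. We find that $P_T(y,\Gamma)=0$ implies
\[
 \Prb\Big(u(T)\in\Gamma,\ \int_0^T|A^\gamma w|^2dr<R\Big)=0 .
\]
Letting $R\to\infty$ and exchanging $x$ and $y$ shows that $P_T(x,\cdot)$ and $P_T(y,\cdot)$ are equivalent.

Now let $x\in H$ and $t>T$. Since $P_{t-T}(x,E)=1$, the Markov property shows that $P_t(x,\cdot)$ is equivalent to $P_T(0,\cdot)$. As $T$ is arbitrary, the lemma follows.
\end{proof}

For the rest of the paper $u$ is the solution with $u(0)=z_0$, which has law $\mu$. We write $u=\bar z+\bar v$, so that $\bar v(0)=0$, and set
\[
 \rho_T=\frac1T\int_0^T\operatorname{Law}(u(t))\,dt .
\]
The distance $\|\cdot\|_{TV}$ is the supremum of the differences over Borel sets.

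\begin{Prop}\label{prop:key}
For $0<T\leq1$, $\rho_T$ is absolutely continuous with respect to $\mu$. Moreover $\|\rho_{2^{-m}}-\mu\|_{TV}\to0$ as $m\to\infty$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i), given Proposition~\ref{prop:key}]
By Lemma~\ref{lem:coupling}, each $\rho_T$, each transition probability and each invariant measure is equivalent to $P_1(0,\cdot)$. The first part of the proposition gives $P_1(0,\cdot)\ll\mu$. If $P_1(0,\Gamma)=0$, then $\rho_T(\Gamma)=0$ for all $T$, and the second part gives $\mu(\Gamma)=0$.
\end{proof}

\subsection{Regularity of the Residual}

\begin{Lem}\label{lem:vbar}
Almost surely, $\bar v\in C([0,1];D(A^\theta))$.
\end{Lem}

\begin{proof}
Recall that $D(A^{1/4})\subset L^4$. By \eqref{eq:B},
\[
 |A^{1/4}e^{-\nu rA}B(f,g)|\leq cr^{-3/4}\|f\|_4\|g\|_4 .
\]
A contraction argument therefore solves the equation for $\bar v$ in $C(D(A^{1/4}))$, starting from any time $t$ at which $\bar v(t)\in D(A^{1/4})$, for a time at least
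\[
 c\big(1+|A^{1/4}\bar v(t)|+\sup\|\bar z\|_4\big)^{-4}.
\]
This solution agrees with $\bar v$ by uniqueness. If it blew up at a time $t_*\leq1$, then $|A^{1/4}\bar v(t)|^4$ would grow at least like $(t_*-t)^{-1}$. That is impossible, since $|A^{1/4}\bar v|^4\leq|\bar v|^2\|\bar v\|^2$ is integrable.

Thus $B(u)$ is bounded in $V'$, and \eqref{eq:mild} shows that $\bar v$ is bounded in $H^{r}$ for every $r<1$. Choose $r$ with $2\theta-1<r<\min\{2\gamma,1\}$. By Lemma~\ref{lem:z}, $\bar z$ is bounded in $L^\infty\cap H^{r_1}$ for some $r_1\in(r,1)$. By (S4), $u\otimes u$ is bounded in $H^r$. So $B(u)$ is bounded in $D(A^{r/2-1/2})$ by \eqref{eq:B}. Since $\theta<r/2+1/2$, one more use of \eqref{eq:mild} completes the proof.
\end{proof}

\subsection{A Drift that Preserves the Gaussian Measure}

For $n\geq0$ put
\[
 N=2^n,\qquad L=N^{19/20},\qquad K=N^{\delta/100}.
\]
Choose $\Lambda=\Lambda_n\in[N,2N)$ such that
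\begin{equation}\label{eq:shell}
 \#\{k:\Lambda<\lambda_k\leq\Lambda+L\}\leq cL .
\end{equation}
This is possible because, by (S1), the average of the left side over $\Lambda\in[N,2N)$ is at most $cL$. Let $H_n=\Pi_\Lambda H$, let $\mu_n$ be the projection of $\mu$ onto $H_n$, and put $\Pi'=\Pi_\Lambda-\Pi_L$. On $H_n$ we define the vector field
\[
 G_n(x)=A^{-s}\Pi'B(\Pi_Kx,\Pi'A^sx).
\]
It acts on the coordinates $\Pi'A^sx$ by a skew-symmetric matrix. Since $K\leq L$, this matrix depends only on the other coordinates. Hence
\begin{equation}\label{eq:divfree}
 \operatorname{div}G_n=0,\qquad (G_n(x),A^{2s}x)=0 .
\end{equation}
The density of $\mu_n$ is proportional to $\exp(-\nu|A^sx|^2)$, so the flow of $G_n$ preserves $\mu_n$.

The projection $x=\Pi_\Lambda u$ satisfies
\begin{equation}\label{eq:proj}
 dx=-(\nu Ax+G_n(x))\,dt+A^{-\gamma}(\Pi_\Lambda dW-F_n\,dt),
\end{equation}
where
\[
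 F_n=A^\gamma\big(\Pi_\Lambda B(u)-G_n(\Pi_\Lambda u)\big).
\]
The next result says that $|F_n|^2$ is smaller than $N$ by a power.

\begin{Prop}\label{prop:cost}
Let
\[
 C_T=\sup_{n\geq0}\frac1{TN^{1-\kappa}}\int_0^T|F_n|^2dt .
\]
Then $\epsilon(R):=\sup_{0<T\leq1}\Prb(C_T\geq R)$ tends to zero as $R\to\infty$.
\end{Prop}

\begin{proof}
For smooth $a\in V$, define the operator $J_a:H\to H_n$, which is linear in $a$, by
\[
 J_af=A^\gamma\Pi_\Lambda B(a,f)-A^{-1/2}\Pi'B(a,\Pi'A^sf).
\]
With $a=\Pi_Ku$ and $y=\Pi_K^\perp u$, we have
\begin{equation}\label{eq:split}
 F_n=J_a(\bar v+\Pi_L\bar z)+A^\gamma\Pi_\Lambda B(y,a)+A^\gamma\Pi_\Lambda B(y,y)+J_a\Pi_L^\perp\bar z .
\end{equation}
Note that $\|a\|_{C^2}\leq cK^2|u|$ by (S1).

\emph{Step 1: the first three terms.} By \eqref{eq:B} and (S4), used with the exponent $\theta$ for the first part of $J_a$ and with the exponent $0$ for the second,
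\[
 |J_af|\leq c\|a\|_{C^2}N^{s-\theta}|A^\theta f| .
\]
Since $0<\theta-1/2<1/4$, (S2) and (S4) applied to $(y\cdot\nabla)a$ give
\[
 |A^\gamma\Pi_\Lambda B(y,a)|\leq cN^{s-\theta}\|a\|_{C^2}|A^{\theta-1/2}u| .
\]
Using \eqref{eq:B} with the exponent $\gamma-\kappa$, and (S4), we obtain
\[
 |A^\gamma\Pi_\Lambda B(y,y)|\leq cN^{1/2+\kappa}\|y\|_\infty|A^{\gamma-\kappa}u| .
\]
Finally, since $\theta-\delta/2>1/2$, Sobolev embedding gives
\[
 \|y\|_\infty\leq\|\Pi_K^\perp\bar z\|_\infty+cK^{-\delta/2}|A^\theta\bar v| .
\]

\emph{Step 2: the last term.} We claim that for every deterministic smooth $e\in V$,
\begin{equation}\label{eq:HS}
 \E|J_e\Pi_L^\perp\bar z(t)|^2\leq c\|e\|_{C^1}^2N^{19/20}.
\end{equation}
Normalize $\|e\|_{C^1}=1$ and let $S_{jk}=(B(e,e_k),e_j)$. The modes of $\bar z(t)$ are independent, so the left side equals
\[
 \frac1{2\nu}\sum_{\lambda_j\leq\Lambda,\ \lambda_k>L}S_{jk}^2m_{jk}^2,\qquad
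 m_{jk}=\lambda_j^\gamma\big(\lambda_k^{-s}-\lambda_j^{-s}\mathbf 1_{\{\lambda_j>L,\ \lambda_k\leq\Lambda\}}\big).
\]
Where the indicator equals one, $|m_{jk}|\leq cN^\gamma L^{-s-1}|\lambda_j-\lambda_k|$. By the second bound in \eqref{eq:S}, these pairs contribute at most
\[
 cN^{2\gamma}L^{-2\gamma-3}N^{7/2}=cN^{1/2+(2\gamma+3)/20}\leq cN^{3/4}.
\]
For all other pairs $\lambda_j<\lambda_k$ and $m_{jk}^2\leq\lambda_k^{-1}$. Put $M=N^{21/20}$. These pairs are covered by four cases, which we estimate using \eqref{eq:S}, the skew-symmetry of $S$, and (S1).
\begin{itemize}
\item The pairs with $\lambda_j\leq L$ contribute at most $cL^{-1}\sum_{\lambda_j\leq L}\lambda_j\leq cL$.
\item The pairs with $\lambda_k>M$ contribute at most $cM^{-1}\sum_{\lambda_j\leq\Lambda}\lambda_j\leq cN^2/M=cL$.
\item The pairs with $\Lambda+L<\lambda_k\leq M$ have $\lambda_k-\lambda_j\geq L$. They contribute at most $cN^{-1}L^{-2}M^{7/2}=cN^{31/40}$.
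\item The pairs with $\Lambda<\lambda_k\leq\Lambda+L$ contribute at most $cL$, by \eqref{eq:shell}.
\end{itemize}
This proves \eqref{eq:HS}. To treat the random field $a$, we expand it in eigenfunctions and use the Cauchy-Schwarz inequality:
\[
 |J_a\Pi_L^\perp\bar z|^2\leq|u|^2\sum_{\lambda_l\leq K}|J_{e_l}\Pi_L^\perp\bar z|^2 .
\]

\emph{Step 3: conclusion.} By \eqref{eq:exps}, $\theta-1/2\leq\gamma-\kappa$. Steps 1 and 2 thus give $|F_n(t)|^2\leq\Xi\,Y_n(t)$ on $[0,1]$, where
\[
 \Xi=c\sup_{t\leq1}\big(1+|A^{\gamma-\kappa}u|+|A^\theta\bar v|\big)^4
\]
is almost surely finite by Lemmas~\ref{lem:z} and~\ref{lem:vbar}, and
\begin{align*}
 Y_n={}&K^4N^{1-2(\theta-\gamma)}\big(1+|A^\theta\Pi_L\bar z|^2\big)
 +N^{1+2\kappa}\big(K^{-\delta}+\|\Pi_K^\perp\bar z\|_\infty^2\big)\\
 &+\sum_{\lambda_l\leq K}|J_{e_l}\Pi_L^\perp\bar z|^2 .
\end{align*}
By (S1), $\E|A^\theta\Pi_L\bar z|^2\leq cL^{2(\theta-\gamma)}$ and $\sum_{\lambda_l\leq K}\|e_l\|_{C^1}^2\leq cK^5$. Together with Lemma~\ref{lem:z}(iii) and \eqref{eq:HS}, this yields
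\[
 \E Y_n(t)\leq c\big(K^4N^{1-\delta/10}+N^{1+2\kappa}K^{-\delta}+K^5N^{19/20}\big)\leq cN^{1-2\kappa}.
\]
Hence
\[
 C_T\leq\Xi\sum_nN^{\kappa-1}\,\frac1T\int_0^TY_n\,dt,
\]
and the sum has expectation at most $c\sum_n2^{-n\kappa}$, uniformly in $T$. The proposition follows from Markov's inequality.
\end{proof}

\subsection{Entropy Estimates}

Write $H_n=H_{n-1}\oplus H_n'$ and $\mu_n=\mu_{n-1}\otimes\mu_n'$, with $H_{-1}=\{0\}$. The eigenvalues of $A$ on $H_n'$ are at least $c_0N$, where $c_0=\min\{1/2,\lambda_1\}$. Put $c_1=\nu c_0/2$. We compare \eqref{eq:proj} with the diffusion
\begin{equation}\label{eq:ref}
 dx=-(\nu Ax+G_n(x))\,dt+A^{-\gamma}\Pi_\Lambda dW .
\end{equation}
It does not explode, since $|A^sx|^2$ is a Lyapunov function by \eqref{eq:divfree}.

\begin{Lem}\label{lem:FK}
The measure $\mu_n$ is invariant for \eqref{eq:ref}. Let $\psi$ be a bounded Borel function on $H_n$ such that $\int e^{\psi(y+y')}\mu_n'(dy')=1$ for every $y\in H_{n-1}$. Then the stationary solution of \eqref{eq:ref} satisfies
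\[
 \E\exp\Big(c_1N\int_0^T\psi(x(t))\,dt\Big)\leq1 .
\]
\end{Lem}

\begin{proof}
Kill the diffusion when it leaves a large ball $O\subset H_n$. The killed semigroup on $L^2(O,\mu_n)$ is associated with the form
\[
 \frac12\int(A^{-\gamma}\nabla g,A^{-\gamma}\nabla\tilde g)\,d\mu_n+\int(G_n,\nabla g)\,\tilde g\,d\mu_n,\qquad g,\tilde g\in H_0^1(O).
\]
The second term is antisymmetric by \eqref{eq:divfree}. The adjoint semigroup is therefore obtained by replacing $G_n$ with $-G_n$, and it is also sub-Markovian. Letting $O\uparrow H_n$, we see that the law at time $t$ of the diffusion started from $\mu_n$ is at most $\mu_n$. Both are probability measures, so they are equal.

Under $\mu_n'$ the $k$th coordinate has variance $(2\nu)^{-1}\lambda_k^{-2\gamma-1}$. We apply the entropy inequality and then the Gaussian logarithmic Sobolev inequality \cite{Gr} in the variable $y'$, and integrate in $y$. This gives
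\begin{equation}\label{eq:LSI}
 \int\psi g^2\,d\mu_n\leq\frac1{\nu c_0N}\int|A^{-\gamma}\nabla g|^2d\mu_n .
\end{equation}
Let $g(t,x_0)$ be the expectation of $\exp(c_1N\int_0^t\psi(x(r))\,dr)$ for the diffusion started at $x_0$, on the event that it has not left $O$ by time $t$. By the Feynman-Kac formula and \eqref{eq:LSI},
\[
 \frac12\frac d{dt}\int g^2d\mu_n=c_1N\int\psi g^2d\mu_n-\frac12\int|A^{-\gamma}\nabla g|^2d\mu_n\leq0 .
\]
Hence $\int g(T)\,d\mu_n\leq1$. Letting $O\uparrow H_n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Fix $T\leq1$, and take $R$ with $\epsilon(R)<1$. Let $\Omega_R=\{C_T<R\}$ and $b(R)=-\log(1-\epsilon(R))$. Let $\varrho$ be the average over $t\in[0,T]$ of the law of $u(t)$ under $\Prb(\cdot\,|\,\Omega_R)$, and let $\varrho_n$ be its projection onto $H_n$. Then
\begin{equation}\label{eq:cond}
 \|\rho_T-\varrho\|_{TV}\leq\epsilon(R).
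\end{equation}

\emph{Step 1: change of measure.} Let $\tau$ be the minimum of $T$ and the first time at which $\int_0^t|F_n|^2dr=RTN^{1-\kappa}$. Let $x^n$ equal $\Pi_\Lambda u$ up to time $\tau$ and solve \eqref{eq:ref} afterwards. On $\Omega_R$ we have $x^n=\Pi_\Lambda u$ on all of $[0,T]$. Define $\tilde\Prb=Z\,\Prb$, where
\[
 Z=\exp\Big(\int_0^\tau(F_n,dW)-\frac12\int_0^\tau|F_n|^2dt\Big).
\]
By \eqref{eq:proj} and Girsanov's theorem, $x^n$ is a stationary solution of \eqref{eq:ref} under $\tilde\Prb$. The definition of $\tau$ gives
\begin{equation}\label{eq:Z}
 \E Z^{-1}\leq\exp(RTN^{1-\kappa}),\qquad \Ent(\Prb\,|\,\tilde\Prb)\leq\tfrac12RTN^{1-\kappa},
\end{equation}
where $\Ent$ denotes relative entropy.

\emph{Step 2: the entropy of one shell.} Let $\psi$ be as in Lemma~\ref{lem:FK}, and put $I=c_1N\int_0^T\psi(x^n)\,dt$. By the Cauchy-Schwarz inequality, Lemma~\ref{lem:FK} and \eqref{eq:Z},
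\[
 \E e^{I/2}\leq(\tilde\E e^I)^{1/2}(\E Z^{-1})^{1/2}\leq\exp\big(\tfrac12RTN^{1-\kappa}\big).
\]
Jensen's inequality under $\Prb(\cdot\,|\,\Omega_R)$ now gives
\[
 c_1NT\int\psi\,d\varrho_n=\E[I\,|\,\Omega_R]\leq RTN^{1-\kappa}+2b(R).
\]
Given any bounded Borel function $\phi$ on $H_n$, take $\psi=\phi-\log\int e^\phi d\mu_n'$. By the concavity of the logarithm,
\[
 \int\phi\,d\varrho_n-\log\int e^\phi\,d(\varrho_{n-1}\otimes\mu_n')\leq\int\psi\,d\varrho_n .
\]
The supremum of the left side over $\phi$ is a relative entropy, by the Donsker-Varadhan formula. We conclude that
\begin{equation}\label{eq:hn}
 h_n:=\Ent(\varrho_n\,|\,\varrho_{n-1}\otimes\mu_n')\leq c\Big(R\,2^{-n\kappa}+\frac{b(R)}{2^nT}\Big),
\end{equation}
with $c$ independent of $n$, $R$ and $T$.

\emph{Step 3: absolute continuity.} Let $\mu_{>m}$ be the projection of $\mu$ onto $H_m^\perp$. The chain rule for relative entropy, and the convergence of relative entropies along an increasing sequence of $\sigma$-fields, give
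\begin{equation}\label{eq:chain}
 \Ent(\varrho\,|\,\varrho_m\otimes\mu_{>m})=\sum_{n>m}h_n,\qquad m\geq-1 .
\end{equation}
Taking $m=-1$ shows that $\Ent(\varrho\,|\,\mu)<\infty$, so $\varrho\ll\mu$. If $\mu(\Gamma)=0$, then \eqref{eq:cond} gives $\rho_T(\Gamma)\leq\epsilon(R)$. Letting $R\to\infty$, we obtain $\rho_T\ll\mu$.

\emph{Step 4: short times.} Now let $T=2^{-m}$. By \eqref{eq:hn}, \eqref{eq:chain} and Pinsker's inequality,
\[
 \|\varrho-\varrho_m\otimes\mu_{>m}\|_{TV}\leq c\big(R\,2^{-m\kappa}+b(R)\big)^{1/2}.
\]
Apply Step 1 with $n=m$. The time averaged law of $x^m$ is $\varrho_m$ under $\Prb(\cdot\,|\,\Omega_R)$, and it is $\mu_m$ under $\tilde\Prb$. By \eqref{eq:Z} and Pinsker's inequality,
\[
 \|\varrho_m-\mu_m\|_{TV}\leq\epsilon(R)+(R\,2^{-m\kappa})^{1/2}.
\]
Combining these two bounds with \eqref{eq:cond}, we get
\[
 \limsup_{m\to\infty}\|\rho_{2^{-m}}-\mu\|_{TV}\leq2\epsilon(R)+c\,b(R)^{1/2}.
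\]
By Proposition~\ref{prop:cost}, the right side tends to zero as $R\to\infty$. This proves Proposition~\ref{prop:key}, and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{Rmk}
In three dimensions $A^{-\gamma}$ is Hilbert-Schmidt exactly when $\gamma>3/4$, so Theorem~\ref{thm:sing} covers all power law noises with finite energy input. We make no claim about $\gamma\leq3/4$ in that dimension.
\end{Rmk}

\end{document}
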